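\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\usepackage{enumerate}
\bibpunct[, ]{(}{)}{,}{a}{}{,}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\br}{\mathbf r}
\newcommand{\one}{\mathbf 1}

\title{Continuous Differentiability of the Integrated Density of States in the One-Dimensional Anderson Model at Every Small Coupling}
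\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the Anderson model
\[
H_\omega=H_0+\sigma V_\omega
\]
on $\Z$ with an arbitrary bounded, non-constant i.i.d.\ potential. We prove that for every sufficiently small $\sigma>0$ the integrated density of states is continuously differentiable on the whole real line. In particular, the Anderson--Bernoulli model has a bounded density of states at every small coupling. Bourgain proved this, away from the spectral edges, for a special class of algebraic couplings. For general couplings, Hart and Vir\'ag proved H\"older continuity with exponent $1-c\sigma$ away from the edges and the center of the band.
\end{abstract}

\section{Introduction}

\subsection{The Model}

Let $\omega_i$, $i\in\Z$, be independent real random variables with a common law $\mathbb P$, and let $\sigma>0$. The one-dimensional Anderson model is the operator on $\ell^2(\Z)$ given by
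\[
(H_\omega\psi)_i=\psi_{i+1}+\psi_{i-1}+\sigma\omega_i\psi_i .
\]
When $\mathbb P$ is carried by two points it is called the Anderson--Bernoulli model. Write $H_{\omega,n}$ for the restriction of $H_\omega$ to $\{1,\dots,n\}$. The integrated density of states (IDS) is the continuous function
\[
\N(E)=\lim_{n\to\infty}\frac1n\,\E\,\#\{\text{eigenvalues of }H_{\omega,n}\text{ below }E\}.
\]
Its derivative, when there is one, is the density of states.

\subsection{The Result}

Any bounded non-constant law can be brought to the normalization below by shifting the energy and rescaling $\sigma$.

\begin{theorem}\label{main}
Suppose that $\mathbb P$ has mean $0$, variance $1$ and support in $[-c_0,c_0]$.
\begin{enumerate}[(a)]
\item For every $K\ge2$ there is $\sigma_0=\sigma_0(c_0,K)>0$ such that for all $0<\sigma\le\sigma_0$ the IDS is continuously differentiable on $\R$. Moreover,
\[
|\N'(E)-\N'(E')|\le C_\sigma\Big(\log\frac1{|E-E'|}\Big)^{-K}\qquad\text{for }0<|E-E'|\le\tfrac12 .
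\]
\item For every $\gamma>0$ there are $\sigma_1>0$ and $C$, depending only on $c_0$ and $\gamma$, such that for all $0<\sigma\le\sigma_1$
\[
\Big|\N'(E)-\frac1{\pi\sqrt{4-E^2}}\Big|\le C\sigma\log\frac1\sigma\qquad\text{for }\gamma\le|E|\le2-\gamma .
\]
\end{enumerate}
\end{theorem}

There is no arithmetic condition on $\sigma$ or on $\mathbb P$, and part (a) includes the center of the band and the spectral edges.

\subsection{Why Differentiability}

The density of states determines the mean spacing of the eigenvalues near a given energy, and by the Thouless formula it also determines the derivative of the Lyapunov exponent. Neither conclusion is available from a H\"older bound with exponent below $1$. Theorem \ref{main} has the following consequences, the second in combination with the recent Poisson limit theorem of \citet{Han}.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main}(a), the Lyapunov exponent is continuously differentiable on $\R$. In the setting of Theorem \ref{main}(b), if $\sigma$ is small enough then for every $E$ with $\gamma\le|E|\le2-\gamma$ the eigenvalues of $n(H_{\omega,n}-E)$ converge in law to a Poisson process of intensity $\N'(E)>0$.
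\end{corollary}

\subsection{Regular and Singular Noise}

If $\mathbb P$ has a bounded density, the estimate of \citet{Wegner} shows that $\N$ is Lipschitz. Under mild regularity assumptions on $\mathbb P$ it is even smooth, see \citet{ST} and \citet{CK}. These proofs pass the regularity of the noise on to the IDS, and they give nothing when $\mathbb P$ is discrete.

For general bounded noise, $\N$ is H\"older continuous with some positive exponent, see \citet{LePage}, \citet{CKM} and \citet{SVW}. Some restriction on $\sigma$ is needed to go further. In the Bernoulli case an argument of Halperin, made rigorous by \citet{ST}, bounds the H\"older exponent by a quantity that tends to $0$ as $\sigma\to\infty$.

\subsection{Beyond H\"older Continuity}

\citet{B12} showed that in the Bernoulli case the H\"older exponent tends to $1$ as $\sigma\to0$, on the set $\gamma<|E|<2-\gamma$. \citet{HV} made this quantitative for all bounded laws. On the same set they proved
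\[
\N(E+\lambda)-\N(E)\le2\sigma^{-3}\lambda^{1-460c_0^3\sigma/\gamma}.
\]
For intervals inside that set, Theorem \ref{main}(b) replaces the right side by $C\lambda$, with $C$ independent of $\sigma$.

\citet{B14} states the conjecture that the Anderson--Bernoulli IDS becomes arbitrarily smooth as $\sigma\to0$, and in particular that its derivative is bounded for all small $\sigma$. He proves that $\N$ is $C^k$ on $|E|<2-\gamma$ when $\sigma$ is a small algebraic number of bounded degree, whose minimal polynomial has coefficients at most $\sigma^{-C}$, and which has a conjugate of modulus at least $1$. Theorem \ref{main} settles the boundedness part of the conjecture. Our method does not reach a second derivative, so it does not settle the smoothness part.

Bourgain's arithmetic assumptions come from the spectral gap theorem of \citet{BY}, which requires distinct products of $n$ matrices to be $e^{-Cn}$ apart. Similar separation is assumed in the work of \citet{HS} and \citet{Kittle} on stationary measures, and in the explicit Bernoulli convolutions with continuous density of \citet{KKLp}. For the dimension of self-similar measures on the line, separation hypotheses were recently removed by \citet{OpenAI} and \citet{KKover}.

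For a general coupling we can only tell products of $n$ transfer matrices apart at precision $e^{-n^5}$. This yields large families of products whose mutual distances are about $e^{-L}$, for some $L$ between $cn$ and $2n^5$ that we cannot choose. We replace a block of the random product by another member of its family, an idea close to the variance summation method of \citet{Kittle}. The main point is that the part of the product following the block randomizes the effect of the replacement. As a result, one replacement removes a whole range of frequencies from the stationary measure, of logarithmic width proportional to $L$. If $L$ is much larger than $n$ we have to wait longer for this gain, but there are correspondingly more blocks to choose from. An induction on scales then shows that the stationary measure has a square-integrable density at every energy. The density of states is essentially a convolution of two such densities.

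The paper is organized as follows. Section \ref{sect2} sets up the transfer matrices and states four theorems about them and their stationary measure. In Section \ref{sect3} we construct the families of nearly equal products (Theorem \ref{cells}). In Section \ref{sect4} we control the stationary measure at coarse scales (Theorem \ref{coarse}), which starts the induction. Section \ref{sect5} proves the cancellation caused by one replacement (Theorem \ref{cancel}). Section \ref{sect6} carries out the induction (Theorem \ref{L2}), and Section \ref{sect7} returns to the IDS.

\section{Preliminaries}\label{sect2}

The spectrum lies in $[-2-c_0\sigma,2+c_0\sigma]$, and we always assume $|E|\le2+2c_0\sigma$. The letters $c,C$ denote positive constants depending only on $c_0$, and the same holds for the constants implicit in $O(\cdot)$ and $\asymp$. We assume throughout that $\sigma$ is small in terms of $c_0$ and of any fixed exponents, such as $K$ or $N$, in the statement at hand. All estimates are uniform in $E$. We fix
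\[
\eta=10^{-5},\qquad \eps=10^{-6}.
\]

\subsection{Transfer Matrices}

Let $G=SL_2(\R)$, with the operator norm, and put
\[
T_i=\begin{bmatrix}E-\sigma\omega_i&-1\\1&0\end{bmatrix},\qquad
U_+(a)=\begin{bmatrix}1&a\\0&1\end{bmatrix},\qquad
U_-(b)=\begin{bmatrix}1&0\\b&1\end{bmatrix}.
\]
We use the coordinates of \citet{PF}, modified near the edges. Define
\[
\kappa=\max(1-E^2/4,\sigma)^{1/2},\quad \ts=\frac\sigma\kappa,\quad
A=\begin{bmatrix}1&-E/2\\0&\kappa\end{bmatrix},\quad
R=\begin{bmatrix}E/2&-(1-E^2/4)/\kappa\\ \kappa&E/2\end{bmatrix}.
\]
Then $\sigma\le\ts\le\sqrt\sigma$, and a computation gives
\[
g_i:=AT_iA^{-1}=U_+(-\ts\omega_i)R .
\]
If $1-E^2/4\ge\sigma$, then $R$ is the rotation by the angle $\theta\in(0,\pi)$ with $E=2\cos\theta$. Otherwise $\kappa=\sqrt\sigma$ and $R=\pm I+O(\kappa)$. In both cases
\begin{equation}\label{step}
\|R\|,\ \|g_i\|\le1+C\sqrt\sigma .
\end{equation}
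We write $W_n=g_1g_2\cdots g_n$. With $S=\operatorname{diag}(1,-1)R$ we have $g_i^{-1}=Sg_iS^{-1}$, so
\begin{equation}\label{reverse}
W_n^{-1}\text{ has the same law as }SW_nS^{-1}.
\end{equation}

\subsection{The Projective Line}

We identify the projective line with $\T=\R/\pi\Z$, with Lebesgue measure $dx$ of total mass $1$ and metric $d(x,y)=|\sin(x-y)|$. A bold letter $\bx$ denotes a unit vector in the direction $x$. We put $e_k(x)=e^{2ikx}$, write $\nu(\phi)=\int\phi\,d\nu$, and define $\hat\nu(k)=\nu(e_{-k})$.

The action of $g\in G$ on $\T$ is written $g\cdot x$. It has derivative $|g\bx|^{-2}$ and satisfies
\begin{equation}\label{mobius}
d(g\cdot x,g\cdot y)=\frac{d(x,y)}{|g\bx|\,|g\by|}.
\end{equation}
The push-forward of a density $f$ is $g_*f(x)=f(g^{-1}\cdot x)\,|g^{-1}\bx|^{-2}$.

Each $g$ has a singular value decomposition
\begin{equation}\label{svd}
g=\|g\|\,\bp\,\bq^{\mathsf T}+\|g\|^{-1}\bp^\perp(\bq^\perp)^{\mathsf T},
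\end{equation}
and we call $p,q\in\T$ the \emph{directions} of $g$. For $t\ge0$ let $\PP_t$ be the Poisson kernel with $\hat\PP_t(k)=\exp(-|k|e^{-t})$. If $\|g\|^2\asymp e^t$, then \eqref{svd} gives
\begin{equation}\label{poisson}
|g^{-1}\bx|^{-2}\asymp\frac{e^t}{(1+e^td(x,p))^2}\asymp\PP_t(x-p).
\end{equation}
It also gives
\begin{equation}\label{attract}
d(g\cdot y,p)\le\|g\|^{-2}\,|\langle\bq,\by\rangle|^{-1}.
\end{equation}
In particular $\int d(g\cdot y,p)\,dy\le C\|g\|^{-1}$, and so
\begin{equation}\label{contract}
\Big|\int(\phi\circ g)f\Big|\le C\|\phi'\|_\infty\|f\|_\infty\|g\|^{-1}\qquad\text{whenever }\int f=0 .
\end{equation}

\subsection{The Stationary Measure}

Let $\LL f=\E\,(g_1)_*f$. The group generated by the possible values of $T_1$ contains $U_+(a)$ and $U_-(a)$ for some $a\ne0$, so Furstenberg's theory applies, see \citet{BL}. There is a unique probability measure $\nu=\nu_E$ on $\T$ with $\LL\nu=\nu$. For every $x$ the law of $W_n\cdot x$ converges to $\nu$. Almost surely $\|W_n\|\to\infty$, and the image under $W_n$ of any non-atomic probability measure converges to the point mass at a random \emph{limit point} $X$ with law $\nu$.

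If $\tau$ is a finite stopping time, then $X=W_\tau\cdot X'$, where $X'$ has law $\nu$ and is independent of the past at time $\tau$. Hence
\begin{equation}\label{stop}
\nu(\phi)=\E\,\nu(\phi\circ W_\tau).
\end{equation}
If $f$ is bounded with $\int f=1$ and $\phi$ is continuous, then telescoping gives
\begin{equation}\label{telescope}
\nu(\phi)-\int\phi\,\LL^nf=\sum_{l\ge n}\E\int(\phi\circ W_l)(\LL f-f).
\end{equation}

For $t\ge0$ let $\tau_t$ be the first $n\ge0$ with $\|W_n\|^2\ge e^t$. A random matrix $u$ with the law of $W_{\tau_t}$ is called a \emph{$t$-segment}. By \eqref{step},
\begin{equation}\label{segment}
e^t\le\|u\|^2\le2e^t,\qquad \tau_t\ge ct/\sqrt\sigma .
\end{equation}

We need a way to measure the size of $\nu$ at frequencies near $e^j$. For smooth $\phi$ let
\[
\|\phi\|_{H^{-1}}^2=\sum_k\frac{|\hat\phi(k)|^2}{1+k^2},\qquad
[\phi]^2=\iint\frac{|\phi(x)-\phi(y)|^2}{d(x,y)^{5/4}}\,dx\,dy\asymp\sum_k|k|^{1/4}|\hat\phi(k)|^2 .
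\]
For real $j\ge0$ define
\[
\|\phi\|_{(j)}=e^j\|\phi\|_{H^{-1}}+e^{-j/8}[\phi],\qquad D(j)=\sup\{|\nu(\phi)|:\|\phi\|_{(j)}\le1\}.
\]
Then $\|\phi\|_2\le C\|\phi\|_{(j)}$. With $\langle k\rangle=\max(1,|k|)$, duality gives
\begin{equation}\label{dual}
D(j)^2\asymp\sum_k|\hat\nu(k)|^2\min\big\{(\langle k\rangle e^{-j})^2,\ (\langle k\rangle e^{-j})^{-1/4}\big\}.
\end{equation}
Finally, let $\nu_0=\sum_{|k|<\sigma^{-4/5}}\hat\nu(k)e_k$, so that $\|\nu_0\|_\infty\le3\sigma^{-4/5}$. We say that $\nu$ is \emph{regular up to $t$} if
\[
\|(\nu-\nu_0)*\PP_t\|_2\le\sigma^7 .
\]
This implies regularity up to every smaller $t$.

\subsection{Main Theorems}

Theorem \ref{main} will be deduced from the following statement, which holds at every energy.

\begin{theorem}\label{L2}
Fix $K\ge2$. For small $\sigma$ the measure $\nu$ has a density in $L^2(\T)$, and
\[
\sum_{|k|\ge e^j}|\hat\nu(k)|^2\le\sigma^{10}j^{-2K}\qquad\text{for all }j\ge\log(1/\sigma).
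\]
\end{theorem}

Its proof rests on the next three theorems.

\begin{theorem}\label{cells}
There is $c_1\in(0,1)$, depending only on $c_0$, with the following property. For every integer $n\ge1/\sigma$ there are a number $L\in[c_1n,2n^5]$ and finitely many disjoint Borel subsets of $G$, called \emph{cells}, such that
\begin{enumerate}[(i)]
\item $W_n$ lies in some cell with probability at least $c\,\big(1+\log\frac L{c_1n}\big)^{-2}$;
\item each cell has diameter at most $2e^{-L}$ and contains $W_n$ with positive probability;
\item two independent copies of $W_n$, both conditioned to lie in a given cell, are within distance $e^{-(1+\eta)L}$ with probability at most $e^{-\sqrt n}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{coarse}
Fix $N$. For small $\sigma$,
\begin{enumerate}[(i)]
\item $|\hat\nu(k)|\le\sigma^N$ whenever $\sigma^{-4/5}\le|k|\le e^{1/\sigma}$;
\item every arc of length $r$ has $\nu$-measure at most $\sigma^{-7}r^{1-\eps}$.
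\end{enumerate}
\end{theorem}

\begin{theorem}\label{cancel}
Let $L\ge50/\sigma$ and suppose that $\nu$ is regular up to $L$. Let $\zeta$ be a probability measure on $\{h\in G:\|h-I\|\le e^{-(1-\eta)L}\}$ such that
\[
(\zeta\otimes\zeta)\big\{(h,h'):\|h'^{-1}h-I\|\le e^{-(1+2\eta)L}\big\}\le\delta .
\]
If $|j-1.01L|\le2\eta L$, then for every smooth $\psi$
\[
\Big|\int\nu(\psi\circ h)\,d\zeta(h)\Big|\le\sigma^{-16}\big(\sqrt\delta+e^{-cL}\big)\|\psi\|_{(j)} .
\]
\end{theorem}

\section{Nearly Equal Products}\label{sect3}

\subsection{Two Parabolic Matrices}

In this section $G$ acts on $L^2(G)$ by $gf(x)=f(g^{-1}x)$. Let $B_r=\{g\in G:\|g-I\|\le r\}$, which is a symmetric set. We use two known facts.

The first is the uniform Tits alternative of \citet{Breuillard}. There is an absolute constant $N_0$ such that if $\Sigma\subset G$ is finite and symmetric, contains $I$, and generates a group that is not virtually solvable, then $\Sigma^{N_0}$ contains two elements that freely generate a free group.

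The second consists of Liouville's inequality and the root separation bound, see \citet[Appendix A]{Bugeaud}. Let $P_1\ne0$ and $P_2$ be integer polynomials of degree at most $Cn$ with coefficients at most $e^{Cn}$ in modulus, and let $P_1(\xi')=0$. Then, for a constant $C'$ depending on $C$, either $P_2(\xi')=0$ or $|P_2(\xi')|\ge e^{-C'n^2}$. Also, every root of $P_1$ other than $\xi'$ is at distance at least $e^{-C'n^2}$ from $\xi'$.

Part (i) of the next lemma is a form of an inequality of \citet{SVW}. In part (ii) we pass to a nearby algebraic parameter, a device used for Bernoulli convolutions by \citet{BV}.

\begin{lemma}\label{displace}
Let $\sigma\le|a|,|b|\le1$. For a unit vector $f\in L^2(G)$ put
\[
\Delta(f)=\|U_+(a)f-f\|_2+\|U_-(b)f-f\|_2 .
\]
\begin{enumerate}[(i)]
\item We always have $\Delta(f)\ge c\sigma$.
\item Let $n\ge1/\sigma$ and $r=e^{-n^4}$. If $f$ is supported in a union of at most $2^n$ sets $gB_r$ with $\|g\|\le5^n$, then $\Delta(f)\ge c$.
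\end{enumerate}
\end{lemma}

\begin{proof}
Free groups are not amenable. So in any multiple of the regular representation of the free group of rank two, each unit vector is moved by at least an absolute constant by one of the two generators. For $l=\lceil2/\sigma\rceil$, the matrices $U_+(la)$ and $U_-(lb)$ freely generate a discrete group, by ping-pong. This group acts on $L^2(G)$ by a multiple of its regular representation. Hence $l\Delta(f)\ge c$, which is (i).

For (ii), let $\ell=C_1n$, where $C_1$ is an absolute integer chosen below. Conjugation by $\operatorname{diag}(b,1)$ turns $U_+(a),U_-(b)$ into $U_+(\xi),U_-(1)$, where $\xi=ab$, and changes norms by a factor of at most $1/\sigma$. If $\gamma$ is a word of length at most $2\ell$ in $U_+(\xi)^{\pm1}$ and $U_-(1)^{\pm1}$, then the entries of $\gamma-I$ are integer polynomials in $\xi$ of degree at most $2\ell$ with coefficients at most $5^\ell$ in modulus. Let $\mathcal F$ be the set of all integer polynomials obeying these two bounds.

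We claim that there are a real $\xi'\ne0$ and $s\in[r,e^{-n^2}]$ such that
\begin{equation}\label{approx}
|\xi-\xi'|\le s^2,\qquad\text{and each $P\in\mathcal F$ has $P(\xi')=0$ or $|P(\xi')|\ge\sqrt s$.}
\end{equation}
If $\xi'=\xi$ and $s=r$ do not work, then some $P\in\mathcal F$ has $0<|P(\xi)|<e^{-n^4/2}$. Its leading coefficient has modulus at least $1$, so it has a root $\xi'$ with $|\xi-\xi'|\le e^{-n^4/(4\ell)}$. This root is real, since otherwise it would be too close to its complex conjugate. It is nonzero since $|\xi|\ge n^{-2}$. Now Liouville's inequality gives \eqref{approx} with $s=e^{-n^{5/2}}$.

Let $a'=\xi'/b$ and let $\Gamma$ be the group generated by $U_+(a')$ and $U_-(b)$. By \eqref{approx}, every $\gamma\in\Gamma\setminus\{I\}$ of word length at most $2\ell$ satisfies $\|\gamma-I\|\ge\sigma\sqrt s$. Let $\mu$ give mass $1/2$ to $I$ and mass $1/8$ to each of $U_+(\pm a')$, $U_-(\pm b)$. It acts as a nonnegative operator in every unitary representation. The group $\Gamma$ contains a free group, so by the uniform Tits alternative it contains two free generators of length at most $N_0$. Hence the norm of $\mu$ on $\ell^2(\Gamma)$ is at most an absolute constant $\varrho<1$. In particular $\mu^{*\ell}(\gamma)\le\varrho^\ell$ for all $\gamma$. We choose $C_1$ so that $\varrho^{C_1/2}\le1/2$.

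Next we smooth $f$ at scale $s$. Take a bump function $\chi$ supported in $B_s$ with $\|\chi\|_2=1$ and $\|g\chi-\chi\|_2\le C\|g-I\|/s$, and put
\[
F(x)=\Big(\int|f(y)|^2\chi(y^{-1}x)^2\,dy\Big)^{1/2}.
\]
Then $\|F\|_2=1$. The triangle inequality in $L^2(dy)$, applied with and without the substitution $y\to g^{-1}y$, gives
\[
\|gF-F\|_2\le\|gf-f\|_2,\qquad
\|gF-F\|_2\le\sup_{y\in\operatorname{supp}f}\|(y^{-1}gy)\chi-\chi\|_2\le\frac{C^n\|g-I\|}s .
\]
We use the first bound for $U_+(a)$ and $U_-(b)$, and the second for $U_+(a'-a)$. This gives
\begin{equation}\label{energy}
1-\langle\mu F,F\rangle=\tfrac18\big(\|U_+(a')F-F\|_2^2+\|U_-(b)F-F\|_2^2\big)\le\big(\Delta(f)+C^ns/\sigma\big)^2 .
\end{equation}

The function $F$ is supported in a union $\Omega$ of at most $2^n$ sets $gB_{3s}$. Suppose that $\gamma,\gamma'$ have length at most $\ell$ and that $\gamma x,\gamma'x$ lie in the same one of these sets. Then $\|\gamma'\gamma^{-1}-I\|\le C^ns<\sigma\sqrt s$, so $\gamma=\gamma'$. Thus for each $x$, at most $2^n$ elements of length at most $\ell$ send $x$ into $\Omega$. By the Schur test, the sum of $\langle\gamma F,F\rangle$ over all elements of length at most $\ell$ is at most $2^n$. By Jensen's inequality for the spectral measure of $F$,
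\[
\langle\mu F,F\rangle^\ell\le\langle\mu^{*\ell}F,F\rangle\le2^n\varrho^\ell\le\varrho^{\ell/2}.
\]
So the left side of \eqref{energy} is at least $1-\sqrt\varrho$. Since $s\le e^{-n^2}$, this proves (ii).
\end{proof}

\subsection{Spreading of the Products}

\begin{lemma}\label{spread}
\begin{enumerate}[(i)]
\item For all $n\ge0$ and $M\ge1$,
\[
\Pr(\|W_n\|\le M)\le CMe^{-c\sigma^2n},\qquad \E\|W_n\|^{-1}\le Ce^{-c\sigma^2n}.
\]
\item There is $c_2\in(0,1)$, depending only on $c_0$, such that for $n\ge1/\sigma$ every set of diameter at most $e^{-n^5}$ contains $W_n$ with probability at most $e^{-c_2n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sample $\omega_i$ by drawing two independent values $\omega_i^0,\omega_i^1$ from $\mathbb P$ and choosing one of them with a fair coin. We have
\[
T_1T_2=-U_+(E-\sigma\omega_1)\,U_-(\sigma\omega_2-E).
\]
So averaging $T_1T_2$ over the two coins gives an operator on $L^2(G)$ of the form
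\[
g\,\frac{1+U_+(a)}2\,\frac{1+U_-(b)}2\,g',\qquad a=\sigma(\omega_1^0-\omega_1^1),\quad b=\sigma(\omega_2^1-\omega_2^0),
\]
with $g,g'\in G$ of norm at most $4$. Since $\E(\omega_1^0-\omega_1^1)^2=2$, we have $|a|,|b|\ge\sigma$ with probability at least $c$. For a unit vector $f$ and $f_1=\frac12(f+U_-(b)f)$, the parallelogram law gives
\[
\Big\|\frac{1+U_+(a)}2f_1\Big\|_2^2=1-\tfrac14\|U_-(b)f-f\|_2^2-\tfrac14\|U_+(a)f_1-f_1\|_2^2\le1-\frac{\Delta(f)^2}{20}.
\]
The same applies independently to $T_3T_4$, $T_5T_6$, and so on.

By Lemma \ref{displace}(i), the operator $f\mapsto\E\,T_1\cdots T_nf$ therefore has norm at most $Ce^{-c\sigma^2n}$. So does its unitary conjugate $f\mapsto\E\,W_nf$. Pair the latter with the indicators of $\{\|g\|\le2\}$ and $\{\|g\|\le2M\}$. The second set has Haar measure at most $CM^2$, so we get the first bound in (i). The second bound follows from $\E\|W_n\|^{-1}\le M^{-1}+\Pr(\|W_n\|\le M)$ by optimizing over $M$.

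For (ii), apply the operators one at a time to $\one_{B_r}$, with $r=e^{-n^4}$. Every function that occurs satisfies the support condition of Lemma \ref{displace}(ii). Hence
\[
\|\E\,T_1\cdots T_n\one_{B_r}\|_2\le e^{-cn}\|\one_{B_r}\|_2 .
\]
On a set $gB_{r/3}$, the function on the left is at least $\Pr(T_1\cdots T_n\in gB_{r/3})$. So this probability is at most $Ce^{-cn}$. Finally, confining $W_n$ to a set of diameter $e^{-n^5}$ confines $T_1\cdots T_n=A^{-1}W_nA$ to one set $gB_{r/3}$.
\end{proof}

\subsection{Proof of Theorem \ref{cells}}

\begin{proof}
Put $c_1=c_2/20$ and $L_k=(1+\eta)^kc_1n$. Let $k_*\le C\log n$ be the first index with $L_{k_*}\ge n^5+1$. View matrices as points of $\R^4$, and let $\mathcal D_k$ be the partition into dyadic cubes with side in $(e^{-L_k}/2,e^{-L_k}]$. These partitions are nested. Write $\mathcal D_k(g)$ for the cube containing $g$, and set
\[
I_k(g)=-\log\Pr\big(W_n\in\mathcal D_k(g)\big).
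\]

Lemma \ref{spread}(ii) gives $I_{k_*}\ge c_2n$. By \eqref{step}, at most $e^{5c_1n}$ cubes of $\mathcal D_0$ have positive probability. So $I_0(W_n)\le c_2n/2$ with probability at least $1/2$. On this event some $k<k_*$ satisfies
\begin{equation}\label{jump}
I_{k+1}(W_n)-I_k(W_n)\ge n^{2/3}.
\end{equation}
Since $\sum_{k\ge0}\frac14(k+1)^{-2}<\frac12$, there is a fixed $k<k_*$ for which \eqref{jump} has probability at least $\frac14(k+1)^{-2}$. Let $\mathcal U$ be the corresponding set of matrices, and put $L=L_k$.

The cells are the sets $Q\cap\mathcal U$, where $Q$ runs over the cubes of $\mathcal D_k$ of positive probability such that
\[
\Pr(W_n\in\mathcal U\mid W_n\in Q)\ge\tfrac18(k+1)^{-2}.
\]
Their total probability is at least $\frac18(k+1)^{-2}$, which gives (i), and (ii) is clear. By \eqref{jump}, conditionally on a cell, each cube of $\mathcal D_{k+1}$ has probability at most $8(k+1)^2e^{-n^{2/3}}$. A ball of radius $e^{-(1+\eta)L}$ meets at most $C$ such cubes, which gives (iii).
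\end{proof}

\section{The Stationary Measure at Coarse Scales}\label{sect4}

\subsection{A Band of Small Fourier Coefficients}

We write $O(\sigma^\infty)$ for a quantity bounded by $C_N\sigma^N$ for every $N$. If $\|g\|\le C$, repeated integration by parts shows that there is a constant $C_2$ with
\begin{equation}\label{local}
\Big|\int e_k(g\cdot x)\,e_{-l}(x)\,dx\Big|\le C_N\max(|k|,|l|)^{-N}\qquad\text{if }|k|>C_2|l|\text{ or }|l|>C_2|k| .
\end{equation}
Put $m=\lceil2/\sqrt\sigma\rceil$ and $s=\ts\sqrt m$. Then $\sigma^{3/4}\le s\le2\sigma^{1/4}$, and $\|W_m\|\le C$ by \eqref{step}.

\begin{lemma}\label{band}
If $\sigma^{-0.015}\le s|k|\le\sigma^{-0.025}$, then $\hat\nu(k)=O(\sigma^\infty)$.
\end{lemma}

\begin{proof}
We have $W_m=VR^m$, where
\[
V=\prod_{j=0}^{m-1}(I-\ts\omega_{j+1}Z_j),\qquad Z_j=R^j\begin{bmatrix}0&1\\0&0\end{bmatrix}R^{-j}.
\]
The partial products $V_j$ form a bounded martingale with increments $O(\ts)$, so $\E\|V_j-I\|^2\le Cs^2$. The nonlinear part of $V-I$ is $-\ts\sum_j\omega_{j+1}(V_j-I)Z_j$, which therefore has second moment at most $Cs^4$. It follows that the displacement $\beta(x)=V\cdot x-x$ satisfies, modulo $\pi$,
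\begin{equation}\label{linear}
\beta(x)=\ts\sum_{j=0}^{m-1}\omega_{j+1}z_j^2+\mathrm{err},\qquad\E|\mathrm{err}|\le Cs^2,
\end{equation}
where $z_j$ is the second coordinate of $R^{-j}\bx$. We also have $|\beta'|+|\beta''|\le C\|V-I\|$.

We claim that $\sum_jz_j^4\ge cm$ for every $x$. In the rotation case $z_j^2=\sin^2(x-j\theta)$ and $\sin\theta\ge\sqrt\sigma$. So $\sum_jz_j^2\ge m/2-1/(2\sin\theta)\ge m/4$, which suffices. In the other case $\kappa=\sqrt\sigma$, and for a small constant $\delta$ and $j\kappa\le\delta$ we have
\[
|z_j|=|\sin x\mp j\kappa\cos x|+O(\delta^2+\kappa).
\]
This is at least $\delta/10$ for a third of these indices $j$, and the claim follows.

Call $k$ \emph{admissible} if $\sigma^{-0.01}\le s|k|\le\sigma^{-0.03}$, and put $\Phi_k(x)=\E e^{2ik\beta(x)}$. For admissible $k$ the number $|k|\ts$ is small, and $|\E e^{iy\omega_1}|\le e^{-y^2/4}$ for $|y|\le c$. So \eqref{linear} and the claim give
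\[
|\Phi_k|\le e^{-ck^2s^2}+C|k|s^2\le C\sigma^{0.22},\qquad|\Phi_k''|\le Ck^2s^2\le C\sigma^{-0.06}.
\]
Suppose that all frequencies of $\phi$ are admissible. Since $\E\,\phi\circ V=\sum_le_l\sum_k\hat\Phi_k(l)\hat\phi(k)e_k$, we get
\[
\|\E\,\phi\circ W_m\|_2\le C\sum_l\min(\sigma^{0.22},\sigma^{-0.06}l^{-2})\,\|\phi\|_2\le C\sigma^{0.08}\|\phi\|_2 .
\]

Now let $k$ be as in the statement and $\phi_0=e_{-k}$. Let $\phi_n$ be the part of $\E\,\phi_{n-1}\circ W_m$ with frequencies $C_2^{-n}|k|\le|l|\le C_2^n|k|$. For any fixed $n$ and small $\sigma$, these frequencies are admissible. By \eqref{local}, the discarded part is $O(\sigma^\infty)$ in the supremum norm. So stationarity gives $\hat\nu(k)=\nu(\phi_n)+O(\sigma^\infty)$. Finally,
\[
|\nu(\phi_n)|\le\sigma^{-1/2}\|\phi_n\|_2\le\sigma^{-1/2}(C\sigma^{0.08})^n,
\]
and $n$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{coarse}}

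\begin{proof}[Proof of (i)]
Let $\Lambda=\sigma^{-0.02}/s<\sigma^{-4/5}$ and $f=\sum_{|k|\le\Lambda}\hat\nu(k)e_k$. Put $a_{kl}=\E\int e_k\,(e_{-l}\circ g_1)$. Since $\LL\nu=\nu$, the $l$th Fourier coefficient of $\LL f-f$ is
\[
-\sum_{|k|>\Lambda}\hat\nu(k)a_{kl}\quad\text{if }|l|\le\Lambda,\qquad\qquad\sum_{|k|\le\Lambda}\hat\nu(k)a_{kl}\quad\text{if }|l|>\Lambda .
\]
Each term is either covered by \eqref{local}, or has $|k|\asymp|l|\asymp\Lambda$ and is covered by Lemma \ref{band}. Hence $\|\LL f-f\|_\infty=O(\sigma^\infty)$. For $\Lambda<|k|\le e^{1/\sigma}$, use \eqref{telescope} with $n=0$, together with \eqref{contract} and Lemma \ref{spread}(i). This gives
\[
|\hat\nu(k)|\le\|\LL f-f\|_\infty\sum_{l\ge0}\min\big(1,C|k|e^{-c\sigma^2l}\big)\le C\sigma^{-3}\|\LL f-f\|_\infty=O(\sigma^\infty).\qedhere
\]
\end{proof}

It follows from (i) that for any fixed $N$
\begin{equation}\label{bounded}
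\nu*\PP_t\le\sigma^{-1}\qquad\text{for }0\le t\le N\log(1/\sigma).
\end{equation}
Before proving (ii), we compare stopped products with $\nu$.

\begin{lemma}\label{compare}
For every finite stopping time $\tau$, every $t\ge0$ and every $x$,
\[
\E\big[\,|W_\tau^{-1}\bx|^{-2};\ \tfrac12e^t\le\|W_\tau\|^2\le4e^t\,\big]\le\sigma^{-5}\,(\nu*\PP_t)(x).
\]
\end{lemma}

\begin{proof}
Let $\frac12e^t\le\|g\|^2\le4e^t$. By \eqref{bounded}, the set of $y$ with $|\langle\bq,\by\rangle|\ge\sigma^2$ has $\nu$-measure at least $1/2$. For such $y$, \eqref{attract} and \eqref{poisson} give $\PP_t(x-g\cdot y)\ge c\sigma^4|g^{-1}\bx|^{-2}$. Hence
\[
|g^{-1}\bx|^{-2}\le\sigma^{-5}\int\PP_t(x-g\cdot y)\,d\nu(y).
\]
Now put $g=W_\tau$ and use \eqref{stop}.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $M=\sigma^{-6}$ and $t=(6/\eps)\log M$, and let $u,u_1,u_2,\dots$ be independent $t$-segments. By \eqref{bounded} and Lemma \ref{compare}, $\E|u^{-1}\bx|^{-2}\le M$ for all $x$. So the positive operator $\mathcal Mf=\E\,u_*f$ has norm at most $M$ on $L^\infty$. By \eqref{poisson} we also have $\Pr(d(x,p)\le r)\le CMr$ for $r\ge e^{-t}$, where $p$ is the first direction of $u$. Therefore
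\[
\E|u^{-1}\bx|^{-1}\le Ce^{-t/2}\,\E\big(e^{-t}+d(x,p)\big)^{-1}\le CMte^{-t/2}\le e^{-t/3}.
\]
Iterating this bound gives $\E\|u_1\cdots u_n\|^{-1}\le e^{-nt/3}$.

Given an arc of length $r\le1$, choose $\phi$ above its indicator with $\int\phi\le Cr$ and $\|\phi'\|_\infty\le C/r$. The identity \eqref{telescope} holds equally for $\mathcal M$ and the products $u_1\cdots u_l$. With \eqref{contract} it gives
\[
\nu(\phi)\le CM^nr+CMr^{-1}e^{-nt/3}.
\]
For $n=\lceil6t^{-1}\log(1/r)\rceil$, this is at most $CMr^{1-\eps}$.
\end{proof}

The Poisson kernel $\PP_t$ and the Dirichlet kernels of degree at most $e^t$ are bounded by $C\min(e^t,1/d(x,0))$. So (ii) gives, for all $t\ge0$,
\begin{equation}\label{crude}
\|\nu*\PP_t\|_\infty\le\sigma^{-8}e^{\eps t},\qquad\Big\|\sum_{|k|\le e^t}\hat\nu(k)e_k\Big\|_\infty\le\sigma^{-8}e^{\eps t}.
\end{equation}

\subsection{The Directions of a Segment}

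\begin{lemma}\label{directions}
Let $t\ge1/\sigma$, and let $u$ be a $t$-segment with directions $p,q$. For all $x$ and all $r\ge e^{-t}$,
\[
\E|u^{-1}\bx|^{-2}\le e^{2\eps t},\qquad\Pr(d(x,p)\le r)\le Ce^{2\eps t}r,\qquad\Pr(d(x,q)\le r)\le Ce^{2\eps t}r .
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{compare} and \eqref{crude}. By \eqref{poisson} it implies the second for $r=e^{-t}$, and hence for larger $r$ by covering. The first direction of $u^{-1}$ is perpendicular to $q$, so the third bound follows in the same way once we show $\E|u\bx|^{-2}\le e^{2\eps t}$.

Let $n_0=\lceil t^4\rceil$. Lemma \ref{spread}(i) gives $\Pr(\tau_t>n_0)\le e^{-t}$, and $|u\bx|^{-2}\le2e^t$ always. So
\[
\E|u\bx|^{-2}\le2+\sum_{n\le n_0}\E\big[\,|W_n\bx|^{-2};\ e^t\le\|W_n\|^2\le2e^t\,\big].
\]
By \eqref{reverse}, Lemma \ref{compare} with $\tau=n$, and \eqref{crude}, each term of the sum is at most $C\sigma^{-13}e^{\eps t}$.
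\end{proof}

\section{Cancellation}\label{sect5}

\subsection{Moving Between Scales}

Composition with a $t$-segment lowers the frequency of a test function by a factor $e^t$. The next lemma shows that, as long as $\nu$ is regular, the cost of doing so does not grow with $t$.

\begin{lemma}\label{transport}
Suppose that $\nu$ is regular up to $t$. Let $u$ be a $t$-segment and $\mathcal B$ an event. For $j\ge t$ and smooth $\phi$,
\[
\E\big[\,\|\phi\circ u\|_{(j-t)};\mathcal B\,\big]\le\big(\sigma^{-4}\Pr(\mathcal B)^{1/2}+\sigma\big)\|\phi\|_{(j)} .
\]
In particular, $\E\|\phi\circ u\|_{(j-t)}\le\sigma^{-5}\|\phi\|_{(j)}$ and $D(j)\le\sigma^{-5}D(j-t)$.
\end{lemma}

\begin{proof}
Let $\rho(x)=\E[\,|u^{-1}\bx|^{-2};\mathcal B\,]$. Then $\int\rho=\Pr(\mathcal B)$, and by Lemma \ref{compare} we have $\rho\le\sigma^{-6}+\sigma^{-5}|(\nu-\nu_0)*\PP_t|$. Splitting $\rho$ at height $\sigma^{-6}$ gives
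\begin{equation}\label{rho}
\|\rho\|_2\le\sigma^{-3}\Pr(\mathcal B)^{1/2}+\sigma^2 .
\end{equation}

We claim that for integrable $\Phi\ge0$ and $\alpha\in\{3/2,2\}$,
\begin{equation}\label{kernel}
\E\Big[\Big(\int\Phi(x)\,|u^{-1}\bx|^{-\alpha}dx\Big)^{1/2};\mathcal B\Big]\le Ce^{-(2-\alpha)t/4}\,\|\rho\|_2\Big(\int\Phi\Big)^{1/2}.
\end{equation}
Let $\chi(x)=e^t(1+e^td(x,0))^{-3/2}$ and $F=(\Phi*\chi)^{1/2}$. Since $\int\chi\le C$, we have $\|F\|_2^2\le C\int\Phi$. By \eqref{poisson}, the square root on the left of \eqref{kernel} is at most $Ce^{-(2-\alpha)t/4}F(p)$. On the arc $d(x,p)\le e^{-t}$ we have $F(x)\ge cF(p)$ and $|u^{-1}\bx|^{-2}\ge ce^t$. So
\[
F(p)\le C\int F(x)\,|u^{-1}\bx|^{-2}dx,\qquad\text{and hence}\qquad\E[F(p);\mathcal B]\le C\|F\|_2\|\rho\|_2 .
\]
This proves \eqref{kernel}.

By \eqref{mobius}, a change of variables, and the inequality of arithmetic and geometric means,
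\[
[\phi\circ u]^2=\iint\frac{|\phi(x)-\phi(y)|^2}{d(x,y)^{5/4}}\big(|u^{-1}\bx|\,|u^{-1}\by|\big)^{-3/4}dx\,dy\le\int\Phi(x)\,|u^{-1}\bx|^{-3/2}dx,
\]
where $\Phi(x)=\int|\phi(x)-\phi(y)|^2d(x,y)^{-5/4}dy$. So \eqref{kernel} gives
\[
\E\big[\,[\phi\circ u];\mathcal B\,\big]\le Ce^{-t/8}\|\rho\|_2\,[\phi].
\]

Next write $\phi=\hat\phi(0)+\Psi'$ with $\|\Psi\|_2\le C\|\phi\|_{H^{-1}}$. Then
\[
\phi(u\cdot y)=\hat\phi(0)+|u\by|^2(\Psi\circ u)'(y).
\]
The function $|u\by|^2$ is a combination of $e_{-1},e_0,e_1$ with coefficients $O(e^t)$. Hence $\|\phi\circ u\|_{H^{-1}}\le|\hat\phi(0)|+Ce^t\|\Psi\circ u\|_2$. Now \eqref{kernel} with $\Phi=|\Psi|^2$ and $\alpha=2$ gives
\[
\E\big[\,\|\phi\circ u\|_{H^{-1}};\mathcal B\,\big]\le Ce^t\|\rho\|_2\|\phi\|_{H^{-1}} .
\]
The two bounds and \eqref{rho} prove the first assertion. The bound on $D(j)$ follows from \eqref{stop}.
\end{proof}

\subsection{An Oscillatory Average}

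For the rest of this section fix $L\ge50/\sigma$, and put
\[
t=L/50,\qquad w=L/10^4=t/200 .
\]
Note that $\eta L=w/10$ and $\eps L=w/100$. Let $u_1,u_2,u_3$ be independent $t$-segments and $u=u_1u_2u_3$. Write $p_l,q_l$ for the directions of $u_l$, and let $\br_l=e^{-t/2}\|u_l\|\bq_l$. Then $1\le|\br_l|\le\sqrt2$, and by \eqref{svd}
\begin{equation}\label{rankone}
e^{-t/2}u_l=\bp_l\br_l^{\mathsf T}+O(e^{-t}).
\end{equation}

The next lemma extracts oscillation from a product of independent factors, as in the Fourier decay theorems of \citet{BD} and \citet{Li}. Our directions are so evenly spread that two factors suffice. We use the double large sieve, see \citet[Theorem 7.2]{IK}: for finite measures $\mu_1,\mu_2$ on $[-4,4]$ and $\Xi\ge1$,
\begin{equation}\label{sieve}
\Big|\iint e^{i\Xi\alpha_1\alpha_2}\,d\mu_1(\alpha_1)\,d\mu_2(\alpha_2)\Big|^2\le C\,\Xi\prod_{l=1,2}(\mu_l\otimes\mu_l)\{|\alpha-\alpha'|\le C/\Xi\}.
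\end{equation}

\begin{lemma}\label{oscillate}
Let $Q_1,Q_2$ be real quadratic forms on $\R^2$ of norm $1$, and let $e^{0.45t}\le\Xi\le e^{0.55t}$. Put
\[
\alpha_1=Q_1(\bp_1)\langle\br_1,\bp_2\rangle^2,\qquad\alpha_2=\langle\br_2,\bp_3\rangle^2Q_2(\br_3).
\]
Then $|\E e^{i\Xi\alpha_1\alpha_2}|\le e^{-2w}$.
\end{lemma}

\begin{proof}
Write $M=e^{2\eps t}$. All radii below exceed $e^{-t}$, so Lemma \ref{directions} applies to them. For a form $Q$ of norm $1$, the set $\{x:|Q(\bx)|\le r^2\}$ is covered by two arcs of length $Cr$. It follows that
\[
\Pr(|\alpha_l|<\Xi^{-1/10})\le CM\,\Xi^{-1/40},\qquad l=1,2 .
\]
Given $u_2$, the variables $\alpha_1$ and $\alpha_2$ are independent. Let $\mu_l$ be the conditional law of $\alpha_l$, restricted to $|\alpha|\ge\Xi^{-1/10}$. Let $\pi_l$ be the $l$th factor of the product in \eqref{sieve}.

To bound $\E\pi_1$, write $|\alpha_1|=\langle v,\bp_2\rangle^2$ with $v=|Q_1(\bp_1)|^{1/2}\br_1$. Use primes for an independent copy of $u_1$, with the same $u_2$. Suppose that $|\alpha_1|,|\alpha_1'|\ge\Xi^{-1/10}$ and $|\alpha_1-\alpha_1'|\le C/\Xi$. Then for one choice of sign
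\[
|\langle v\pm v',\bp_2\rangle|\le C\,\Xi^{-0.95},\qquad\text{while}\qquad|v\pm v'|\ge|v|\,d(q_1,q_1')\ge\Xi^{-0.05}d(q_1,q_1').
\]
So $p_2$ lies within $C\,\Xi^{-0.9}/d(q_1,q_1')$ of one of two points determined by $u_1$ and $u_1'$. Applying Lemma \ref{directions} first to $p_2$ and then to $q_1$, we get
\[
\E\pi_1\le CM\,\E\min\Big(1,\frac{\Xi^{-0.9}}{d(q_1,q_1')}\Big)\le CM^2\,\Xi^{-0.9}\log\Xi .
\]
The same bound holds for $\E\pi_2$, with $q_2$ and $p_3$ in the roles of $p_2$ and $q_1$. By \eqref{sieve} and Cauchy--Schwarz,
\[
|\E e^{i\Xi\alpha_1\alpha_2}|\le CM\,\Xi^{-1/40}+CM^2\,\Xi^{-0.4}\log\Xi\le e^{-t/100}.\qedhere
\]
\end{proof}

We write $h^u=u^{-1}hu$. For $h$ at distance about $e^{-L}$ from the identity, $h^u$ moves points by about $e^{-0.94L}$. We now show that this decorrelates every bounded function of frequency about $e^{0.95L}$.

\begin{lemma}\label{decorrelate}
Let $h\in G$ satisfy $e^{-L-w}\le\|h-I\|\le e^{-L+w}$. Let $f$ be a real trigonometric polynomial with $\|f\|_\infty\le1$, all of whose frequencies satisfy $|\log|k|-0.95L|\le w$. Then
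\[
\E\Big|\int f(h^u\cdot y)f(y)\,dy\Big|^2\le Ce^{-w}.
\]
\end{lemma}

\begin{proof}
Let $\beta(y)=h^u\cdot y-y$. We have
\[
\|\beta\|_\infty+\|\beta'\|_\infty\le C\|h^u-I\|\le Ce^{-0.94L+w},\qquad\|f'\|_\infty\le Ce^{0.95L+w},
\]
the last by Bernstein's inequality.

We first freeze $\beta$ on short arcs. Let $\chi$ be the Dirichlet kernel of degree $\lceil e^t\rceil$, normalized by $\|\chi\|_2=1$. Then $\int\chi(y)^2d(y,0)\,dy\le Cte^{-t}$ and $\|\chi'\|_2\le Ce^t$. The integral in the statement equals
\[
\iint\chi(y-z)^2f(y+\beta(y))f(y)\,dy\,dz .
\]
Replacing $\beta(y)$ by $\beta(z)$ changes it by at most $Cte^{-t}\|f'\|_\infty\|\beta'\|_\infty\le e^{-w}$. Replacing one factor $\chi(y-z)$ by $\chi(y+\beta(z)-z)$ changes it by at most $\|\beta\|_\infty\|\chi'\|_2\le e^{-w}$. With $f_z=\chi(\cdot-z)f$, Parseval's identity then gives
\[
\int f(h^u\cdot y)f(y)\,dy=\int\sum_k|\hat f_z(k)|^2e^{2ik\beta(z)}\,dz+O(e^{-w}).
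\]
The weights $|\hat f_z(k)|^2$ are not random, their sum over $k$ is at most $1$, and they vanish unless $|\log|k|-0.95L|\le w+1$. Now expand the squared modulus. Pairs $(z,z')$ with $d(z,z')<e^{-w}$ contribute $O(e^{-w})$. So it suffices to prove
\begin{equation}\label{twopoint}
\big|\E\,e^{2ik\beta(z)-2ik'\beta(z')}\big|\le e^{-w}
\end{equation}
for $d(z,z')\ge e^{-w}$ and $k,k'$ in the range above.

Consider the quadratic forms
\[
Q(v)=\det\big(v,(h-I)v\big),\qquad Q'(v)=2k\langle v,\bz\rangle^2-2k'\langle v,\bz'\rangle^2 .
\]
The coefficients of $Q$ determine the traceless part of $h-I$, and $\operatorname{tr}(h-I)=-\det(h-I)$. So $\|Q\|\asymp\|h-I\|$. Evaluating $Q'$ at a unit vector perpendicular to $\bz'$ shows that $2|k|e^{-2w}\le\|Q'\|\le2|k|+2|k'|$. Therefore $\Xi=e^{3t}\|Q\|\|Q'\|$ satisfies $|\log\Xi-t/2|\le4w+C$, and so lies in the range of Lemma \ref{oscillate}.

Since $\det u=1$,
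\[
\beta(z)=\det\big(\bz,(h^u-I)\bz\big)+O(\|h^u-I\|^2)=Q(u\bz)+O(e^{-1.8L}).
\]
Insert \eqref{rankone}, and define $\alpha_1,\alpha_2$ with $Q_1=Q/\|Q\|$ and $Q_2=Q'/\|Q'\|$. We obtain
\[
2k\beta(z)-2k'\beta(z')=\Xi\alpha_1\alpha_2+O(e^{-t/2+2w}).
\]
Now \eqref{twopoint} follows from Lemma \ref{oscillate}.
\end{proof}

\subsection{Proof of Theorem \ref{cancel}}

\begin{proof}
Assume $\|\psi\|_{(j)}=1$. Put $\psi_u=\psi\circ u$ and $j'=j-3t$, so that $|j'-0.95L|\le w/5$. Since $hu=uh^u$, \eqref{stop} gives
\begin{equation}\label{conj}
\int\nu(\psi\circ h)\,d\zeta(h)=\E\int\nu(\psi_u\circ h^u)\,d\zeta(h).
\end{equation}
Three applications each of Lemma \ref{transport} and of the first bound in Lemma \ref{directions} give
\begin{equation}\label{psiu}
\E\|\psi_u\|_{(j')}\le\sigma^{-15},\qquad\E\|\psi_u\|_2^2\le Ce^{6\eps t}.
\end{equation}

Let $f$ be the part of the Fourier series of $\nu$ with $|\log|k|-0.95L|\le w$. Regularity up to $L$ gives $\|f\|_2\le1$, and \eqref{crude} gives $\|f\|_\infty\le e^{2\eps L}$.

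We first discard $\nu-f$. All of its frequencies satisfy $|\log\langle k\rangle-j'|\ge0.8w$. By \eqref{crude}, their contribution to the sum in \eqref{dual}, taken at $j'$, is at most $C\sigma^{-16}e^{2\eps L-w/5}$. So $|(\nu-f)(\phi)|\le e^{-w/20}\|\phi\|_{(j')}$ for all smooth $\phi$. Since $\|h^u\|\le2$, composition with $h^u$ changes the norm $\|\cdot\|_{(j')}$ by at most a constant factor. Hence $\nu-f$ contributes at most $C\sigma^{-15}e^{-w/20}$ to the right side of \eqref{conj}.

The contribution of $f$ is $\E\int\psi_uF_u$, where $F_u=\int(h^u)_*f\,d\zeta(h)$. Expand
\[
\|F_u\|_2^2=\iint\big\langle(h^u)_*f,\,(h'^u)_*f\big\rangle\,d\zeta(h)\,d\zeta(h').
\]
Pairs with $\|h'^{-1}h-I\|\le e^{-(1+2\eta)L}$ contribute at most $C\delta$, since $\|f\|_2\le1$. For any other pair, $h'^{-1}h$ satisfies the hypothesis of Lemma \ref{decorrelate}, and a change of variables gives
\[
\big\langle(h^u)_*f,\,(h'^u)_*f\big\rangle=\int f\big((h'^{-1}h)^u\cdot y\big)f(y)\,dy+O(e^{-L/2}).
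\]
Thus $\|F_u\|_2^2\le C\delta+\Theta$, where $\Theta\ge0$ and $\E\Theta\le Ce^{4\eps L-w/2}$. By \eqref{psiu},
\[
\E\,\|\psi_u\|_2\|F_u\|_2\le C\sqrt\delta\,\E\|\psi_u\|_2+\big(\E\|\psi_u\|_2^2\;\E\Theta\big)^{1/2}\le C\sigma^{-15}\sqrt\delta+e^{-w/5}.
\]
Adding the two contributions proves the theorem.
\end{proof}

\section{The Induction on Scales}\label{sect6}

\subsection{Replacing a Block}

\begin{lemma}\label{gain}
Let $n\ge\sigma^{-2}$, let $L$ be given by Theorem \ref{cells}, and put $J=1.01L$ and $m=\lceil\sigma^{-1/4}(L/n)^{1/2}\rceil$. If $\nu$ is regular up to $L$, then
\[
D(J)\le2^{-m}D(J-\eta L)+e^{-n^{1/3}}.
\]
\end{lemma}

\begin{proof}
Let $t=\eta L/m$ and $a=W_{\tau_t}$. Cut the sequence $g_1,g_2,\dots$ into blocks of length $n$, with products $b_1,b_2,\dots$. By \eqref{segment}, there is a deterministic number
\[
r\ge c\,\sigma^{-1/4}(L/n)^{1/2}
\]
such that the first $r$ blocks always end by time $\tau_t$. Let $\mathcal B$ be the event that none of $b_1,\dots,b_r$ lies in a cell. By Theorem \ref{cells}(i), and since $L/n\ge c_1$,
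\begin{equation}\label{bad}
\Pr(\mathcal B)\le\exp\Big(-\frac{c\,\sigma^{-1/4}(L/n)^{1/2}}{(1+\log(L/c_1n))^2}\Big)\le\exp(-c\sigma^{-1/4}).
\end{equation}

Outside $\mathcal B$, let $b_l$ be the first block that lies in a cell, and write $a=b_1\cdots b_lv$. Given the whole sequence, draw $b'$ from the law of $W_n$ conditioned on that cell. Replacing $b_l$ by $b'$ preserves the index $l$ and the law of the sequence of blocks. So it preserves the law of the limit point on the complement of $\mathcal B$.

Before the replacement the limit point is $a\cdot X'$, where $X'$ is the limit point of the matrices after time $\tau_t$. After the replacement it is
\[
b_1\cdots b_{l-1}b'v\cdot X'=ah\cdot X',\qquad h=v^{-1}b_l^{-1}b'v .
\]
Here $X'$ has law $\nu$ and is independent of $(g_1,\dots,g_{\tau_t},b')$. Let $\zeta$ be the conditional law of $h$ given $g_1,\dots,g_{\tau_t}$. We have shown that
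\begin{equation}\label{replace}
\nu(\phi)=\E\big[\nu(\phi\circ a);\mathcal B\big]+\E\Big[\int\nu(\phi\circ a\circ h)\,d\zeta(h);\ \mathcal B^c\Big].
\end{equation}

All of $W_0,\dots,W_{\tau_t}$ have squared norm at most $2e^t$, so $\|b_l\|,\|v\|\le2e^t$. Every matrix in the cell of $b_l$ has norm at most $3e^t$. If $h,h'$ correspond to $b',b''$, then
\[
h-I=v^{-1}b_l^{-1}(b'-b_l)v,\qquad h'^{-1}h-I=v^{-1}b''^{-1}(b'-b'')v .
\]
The outer factors change norms by at most $Ce^{3t}\le e^{\eta L/2}$ in either direction. So by Theorem \ref{cells}(ii) and (iii), $\zeta$ satisfies the hypotheses of Theorem \ref{cancel} with $\delta=e^{-\sqrt n}$.

Let $J-\eta L+t\le j\le J$ and $\|\phi\|_{(j)}\le1$. By Lemma \ref{transport} and \eqref{bad}, the first term of \eqref{replace} is at most $\frac12D(j-t)$ in modulus. For the second term, apply Theorem \ref{cancel} to $\psi=\phi\circ a$ at the scale $j-t$, and then Lemma \ref{transport}. This gives
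\[
D(j)\le\tfrac12D(j-t)+\sigma^{-21}\big(e^{-\sqrt n/2}+e^{-cL}\big)\le\tfrac12D(j-t)+\tfrac12e^{-n^{1/3}}.
\]
Using this $m$ times, starting from $j=J$, proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{L2}}

\begin{proof}
Put $B=K+1$, $N=12B+22$ and $j_0=N\log(1/\sigma)$. We will show that
\begin{equation}\label{goal}
D(j)\le\sigma^{10}j^{-B}
\end{equation}
for all $j\ge j_0$. By \eqref{dual}, this bounds the Fourier coefficients with $|k|\ge e^{j_0}$ as required. Those with $1/\sigma\le|k|\le e^{j_0}$ are covered by Theorem \ref{coarse}(i).

\medskip\noindent\emph{Propagation.}
Suppose that \eqref{goal} holds on $[j_0,t]$. By \eqref{dual} and Theorem \ref{coarse}(i),
\[
\|(\nu-\nu_0)*\PP_{t+1}\|_2^2\le\sum_{\sigma^{-4/5}\le|k|\le e^{j_0}}|\hat\nu(k)|^2+C\sum_{0\le l\le t-j_0}D(j_0+l)^2\le\sigma^{14},
\]
so $\nu$ is regular up to $t+1$. We can therefore apply Lemma \ref{transport} on a range that grows by one unit at a time. This proves the following statement.
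\begin{quote}
$(*)$ Let $j_0\le j_1\le j_2$. Suppose that \eqref{goal} holds on $[j_0,j_1]$ and that $D(j_1)\le\sigma^{15}j_2^{-B}$. Then $D(j)\le\sigma^{-5}D(j_1)$ on $[j_1,j_2]$, the bound \eqref{goal} holds on $[j_0,j_2]$, and $\nu$ is regular up to $j_2$.
\end{quote}
The factor $\sigma^{-5}$ appears only once, because each $D(j)$ is compared directly with $D(j_1)$.

\medskip\noindent\emph{The first scale.}
Consider the sum \eqref{dual} at $j=j_0$. The terms with $|k|<\sigma^{-4/5}$ contribute at most $\sigma^{2N-3}$. The terms with $\sigma^{-4/5}\le|k|\le\sigma^{-20N}$ contribute at most $\sigma^{2N}$, by Theorem \ref{coarse}(i). The remaining terms contribute at most $\sigma^{2N}$, by \eqref{crude}. Hence $D(j_0)\le\sigma^{N-2}$. Put $J_0=\sigma^{-2}$. By $(*)$, the bound \eqref{goal} holds on $[j_0,J_0]$, and
\[
D(J_0)\le\sigma^{N-7}=\sigma^{15}J_0^{-6B}.
\]

\medskip\noindent\emph{The inductive step.}
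Suppose that for some $J_i\ge\sigma^{-2}$
\begin{equation}\label{hyp}
\text{\eqref{goal} holds on }[j_0,J_i],\qquad D(J_i)\le\sigma^{15}J_i^{-6B}.
\end{equation}
Take $n=\lceil2J_i/c_1\rceil$, let $L$ be given by Theorem \ref{cells}, and set $J_{i+1}=1.01L$. Then $2J_i\le L\le J_{i+1}\le J_i^6$. By $(*)$, the bound \eqref{goal} holds on $[j_0,J_{i+1}]$, the measure $\nu$ is regular up to $L$, and $D(J_{i+1}-\eta L)\le\sigma^{-5}D(J_i)$. So Lemma \ref{gain} gives
\[
D(J_{i+1})\le\exp\big(-c\,\sigma^{-1/4}(J_{i+1}/J_i)^{1/2}\big)\,\sigma^{10}J_i^{-6B}+e^{-J_i^{1/3}}.
\]
For small $\sigma$, the first exponential is at most $\frac12\sigma^5(J_{i+1}/J_i)^{-6B}$, whatever the value of $J_{i+1}/J_i\ge1$. The last term is at most $\frac12\sigma^{15}J_i^{-36B}\le\frac12\sigma^{15}J_{i+1}^{-6B}$. So \eqref{hyp} holds with $J_{i+1}$ in place of $J_i$. Since $J_i\to\infty$, this proves \eqref{goal}.
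\end{proof}

\section{Proof of Theorem \ref{main}}\label{sect7}

We now display the dependence on $E$. If $A^{-1}\bx$ is proportional to $(1,y)$, then $R\bx$ is proportional to $(E/2-y,\kappa)$. So the slope of $A^{-1}\bx$ is
\[
y=E/2-\kappa\cot(R\cdot x).
\]
Push-forward by this map is an operator $\mathcal S_E:L^2(\T)\to L^2(\R)$ of norm at most $C\kappa^{-1/2}$. Let $\rho_E$ be the density of $\nu_E$, and let $f_E=\mathcal S_E\rho_E$. Then $f_E$ is the stationary density of the slope under the original matrices $T_i$.

Formulas for increments of the IDS in terms of stationary measures are known, see \citet{DGK}. We include a proof of the version we need.

\begin{lemma}\label{increment}
Let $E_1<E_2$. Let $\omega,Y_1,Y_2$ be independent, where $\omega$ has law $\mathbb P$ and $Y_l$ has density $f_{E_l}$. Then
\[
\N(E_2)-\N(E_1)=\Pr(E_1\le\sigma\omega+Y_1+Y_2<E_2).
\]
\end{lemma}

\begin{proof}
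Subtract $E_2$ from the first $k$ diagonal entries of $H_{\omega,n}$ and $E_1$ from the others. Let $n_k$ be the number of negative eigenvalues of the resulting matrix. Then $n_n-n_0$ counts the eigenvalues of $H_{\omega,n}$ in $[E_1,E_2)$, and $n_k-n_{k-1}\in\{0,1\}$.

Let $y$ be the last diagonal entry of $(E_2-H_{[1,k-1]})^{-1}$, and let $y'$ be the first diagonal entry of $(E_1-H_{[k+1,n]})^{-1}$, where the subscripts denote restrictions of $H_\omega$. Then $y$ is the slope of $T_{k-1}\cdots T_1(1,0)^{\mathsf T}$ at energy $E_2$, and this slope is infinite exactly when the inverse does not exist. So $y$ converges in law to $Y_2$ as $k\to\infty$. Likewise $y'$ converges in law to $Y_1$ as $n-k\to\infty$. The variables $\omega_k,y,y'$ are independent.

When $y$ and $y'$ are finite, the Schur complements at site $k$ of the matrices defining $n_{k-1}$ and $n_k$ are $\sigma\omega_k+y+y'-E_1$ and $\sigma\omega_k+y+y'-E_2$. The two matrices agree in all entries other than $(k,k)$. By additivity of inertia, $n_k-n_{k-1}$ is the indicator of $E_1\le\sigma\omega_k+y+y'<E_2$. Now take expectations, average over $k$ and let $n\to\infty$.
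\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
In this proof constants may depend on $\sigma$. Let $\delta=|E-E'|$ be small. The matrices $g_i$ are Lipschitz functions of $E$. Compare each of $\nu_E,\nu_{E'}$ with the corresponding $\LL^n1$, using \eqref{telescope}, \eqref{contract} and Lemma \ref{spread}(i). This gives
\[
|\hat\nu_E(k)-\hat\nu_{E'}(k)|\le C_\sigma|k|\big(e^{-c\sigma^2n}+C_\sigma^n\delta\big).
\]
For a suitable $n$ the right side is at most $C_\sigma|k|\delta^\alpha$, with $\alpha=\alpha(\sigma)\in(0,1)$.

Truncate the Fourier series of $\rho_E$ and $\rho_{E'}$ at degree $M=\delta^{-\alpha/3}$. The two truncations differ by at most $C_\sigma\delta^{\alpha/2}$ in $L^2$. By Theorem \ref{L2}, the two remainders have norm at most $C_\sigma|\log\delta|^{-K}$. For a trigonometric polynomial $f$ of degree at most $M$, the map $(E,y)\mapsto\mathcal S_Ef(\cdot+y)$ into $L^2(\R)$ is Lipschitz with constant $C_\sigma M\|f\|_2$. Therefore
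\[
\|f_E-f_{E'}\|_2+\sup_{|y|\le\delta}\|f_E(\cdot+y)-f_E\|_2\le C_\sigma|\log\delta|^{-K}.
\]
By Cauchy--Schwarz, the function
\[
\Psi(E_1,E_2,y)=\E\,(f_{E_1}*f_{E_2})(y-\sigma\omega)
\]
is jointly continuous, with a modulus of the same form. Lemma \ref{increment} says that $\N(E_2)-\N(E_1)=\int_{E_1}^{E_2}\Psi(E_1,E_2,y)\,dy$. So $\N$ is differentiable for $|E|<2+2c_0\sigma$, with
\begin{equation}\label{dos}
\N'(E)=\E\,(f_E*f_E)(E-\sigma\omega).
\end{equation}
Since $\N$ is locally constant for $|E|>2+c_0\sigma$, this proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Now constants may depend on $\gamma$, but not on $\sigma$. The matrix $R$ is the rotation by $\theta$, we have $\ts\le C\sigma$, and $e^{2i\theta},e^{4i\theta}$ stay away from $1$. A Taylor expansion gives
\[
\LL1(x)=\E\big(1+\ts\omega\sin2x+\ts^2\omega^2\sin^2x\big)^{-1}=1+\tfrac12\ts^2(\cos2x-\cos4x)+O(\sigma^3).
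\]
Let $\phi$ be the combination of $e_{\pm1},e_{\pm2}$ that solves
\[
\phi(x)-\phi(x-\theta)=\tfrac12(\cos2x-\cos4x).
\]
It is real and has bounded coefficients. The function $f=1+\ts^2\phi$ satisfies $|\LL f-f|\le C\sigma^3f$.

Take $n=\lceil C_3\sigma^{-2}\log(1/\sigma)\rceil$ with $C_3$ a large constant. Since $\LL$ preserves positivity, $\|\LL^nf-1\|_\infty\le C\sigma\log(1/\sigma)$. By \eqref{telescope}, \eqref{contract} and Lemma \ref{spread}(i), the Fourier coefficients of $\nu$ and $\LL^nf$ differ by at most $\sigma^2$ for $|k|\le1/\sigma$. Theorem \ref{L2} controls the other coefficients of $\nu$. Hence
\[
\|f_E-\mathcal S_E1\|_2\le C\|\rho_E-1\|_2\le C\sigma\log(1/\sigma).
\]
Now $\mathcal S_E1$ is the Cauchy density with center $E/2$ and width $\kappa$. Its convolution with itself is the Cauchy density with center $E$ and width $2\kappa=\sqrt{4-E^2}$, whose value at $E-\sigma\omega$ is $1/(2\pi\kappa)+O(\sigma^2)$. So (b) follows from \eqref{dos}.
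\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the Thouless formula, the Lyapunov exponent equals $\int\log|E-y|\,\N'(y)\,dy$. Its distributional derivative is a multiple of the Hilbert transform of $\N'$. This is continuous, because $\N'$ has compact support and is Dini continuous by Theorem \ref{main}(a).

\citet[Theorem 1.1]{Han} proves the Poisson limit with intensity $\N'(E)$ at every interior point of the spectrum at which $\N$ has a finite positive derivative. By Theorem \ref{main}(b), this includes all $E$ with $\gamma\le|E|\le2-\gamma$ once $\sigma$ is small.
\end{proof}

\end{document}
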